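\documentclass[a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\numberwithin{equation}{section}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{cor*}{Corollary}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\Haus}{\mathscr H}
\newcommand{\lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\res}{\mathbin{\llcorner}}
\setlist[enumerate]{label=(\roman*)}

\title{\textbf{Space-like capillary graphs over convex domains\\ with integrable or measure data}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider the prescribed Lorentzian mean curvature equation with a capillary boundary condition on an arbitrary bounded convex domain of $\R^m$. For all compatible finite measure data we determine the equation satisfied by the minimiser of the Born--Infeld action: the only possible defect is a transport of charge along light segments, and these cover an $\Haus^{m-1}$-null set. Hence the minimiser is a weak solution up to the boundary for all $L^1$ data, and for all measures if $m=2$. The Dirichlet and entire problems with $L^1$ charge are solved as well. The dimension $m-1$ is optimal, and among $C^2$ domains convexity is necessary. Finally, for $m\geq3$, two large opposite point charges admit no weak solution.
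\end{abstract}

\section{Introduction}

\subsection*{The problem}

Let $\Omega\subset\R^m$, $m\geq2$, be a bounded Lipschitz domain with outer normal $n$, and let $\rho$ and $\psi$ be finite signed measures on $\Omega$ and $\del\Omega$. We are concerned with the solvability of
\begin{equation}\label{eq:P}
-\div\bigg(\frac{Du}{\sqrt{1-|Du|^2}}\bigg)=\rho\quad\text{in }\Omega,\qquad
-\frac{Du\cdot n}{\sqrt{1-|Du|^2}}=\psi\quad\text{on }\del\Omega .
\end{equation}
This problem prescribes the mean curvature of a space-like graph in Minkowski space and its contact angle with the cylinder $\R\times\del\Omega$. It also governs the potential of the charge $\rho$ in Born--Infeld electrostatics. We merge the data into the measure
\[
\mu\doteq\rho-\psi\quad\text{on }\overline\Omega,
\]
with Jordan decomposition $\mu^+-\mu^-$, and we call them \emph{compatible} if $\mu(\overline\Omega)=0$. A Lipschitz function $u$ is \emph{weakly space-like} if $|Du|\leq1$ a.e., and $w=w_u\doteq(1-|Du|^2)^{-1/2}$ is its \emph{tilt function}. Such a function is a \emph{weak solution} to \eqref{eq:P} if $w\in L^1(\Omega)$ and
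\begin{equation}\label{eq:weak}
\int_\Omega wDu\cdot D\eta\,dx=\int_{\overline\Omega}\eta\,d\mu\qquad\text{for every }\eta\in\lip(\overline\Omega).
\end{equation}
For compatible data, the action
\[
I_\mu(v)\doteq J(v)-\int_{\overline\Omega} v\,d\mu,\qquad J(v)\doteq\int_\Omega\mathscr L(Dv)\,dx,\qquad \mathscr L(p)\doteq1-\sqrt{1-|p|^2},
\]
has a unique minimiser in the set $\mathscr A(\Omega)$ of weakly space-like functions with zero mean. Every weak solution equals this minimiser up to a constant (see \cite[Lemma 3.1]{Man26b}).

Since $\mathscr L$ is singular at $|p|=1$, the converse is not automatic. The known obstruction comes from \emph{light segments}, that is, nontrivial segments on which $u$ is affine with slope one. For convex $\Omega$ we set
\[
\Gamma_u\doteq\{(x,y)\in\overline\Omega\times\overline\Omega \ :\ u(x)-u(y)=|x-y|>0\},
\]
and we let $S_u^+$ and $S_u^-$ be the projections of $\Gamma_u$ on the first and second factor. Thus $S_u\doteq S_u^+\cup S_u^-$ is the union of all light segments in $\overline\Omega$, endpoints included. Byeon, Ikoma, Malchiodi and Mari \cite{BIMM} observed that, if $(x,y)\in\Gamma_u$, adding $\delta_x-\delta_y$ to the datum does not change the minimiser. So a minimiser need not be a weak solution.

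Whether it is one was first studied for the Dirichlet and entire problems. Bartnik and Simon \cite{BS82} treated bounded $\rho$. Bonheure, d'Avenia and Pomponio \cite{BDP16} treated radial or locally bounded charges in $\R^m$ and left the general case open. In \cite{BIMM}, $\rho$ is locally square-integrable away from a compact $\Haus^1$-null set, and the Dirichlet minimiser is shown to solve the equation outside $\overline{S_u}$, and everywhere if $m=2$. De Filippis and Mingione \cite{DM26} found the sharp condition on $\rho$ that excludes light segments. They deduced solvability of the Dirichlet problem when $\rho$ belongs locally both to $L^2$ and to a Lorentz space $L(m-1,s)$, $s<\infty$. They also solved the entire problem for admissible charges in $L^q$, $2\le q\le m$, and showed that $\overline{S_u}$ can have positive volume.

The capillary problem has been studied by Maniscalco. In \cite{Man26a} he solved it on convex domains for bounded $\rho$ and $\psi=0$. The closest work to ours is \cite{Man26b}. There, \emph{on a ball}, the minimiser is a weak solution if $\rho\in L^2$ and $\psi\in W^{1,2}$, or if $m\geq3$ and $\rho,\psi\in L^{m-1}$. For $\rho$ as in \cite{BIMM} and $\psi\in L^q$, $q>1$, it is a weak solution \emph{away from} $\overline{S_u}$. On convex domains, $L^{m-1}$ data are shown to exclude interior light segments, but solvability is left open.

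Special configurations aside, all these solvability results need a square-integrable density, because they go through second derivative estimates.

\subsection*{Main results}

Our first theorem requires no symmetry or smoothness of the domain and no integrability beyond $L^1$. It has no exceptional set.

\begin{introthm}\label{thm:A}
Let $\Omega\subset\R^m$ be a bounded convex domain and let $\rho,\psi$ be compatible finite measures. The minimiser $u$ of $I_\mu$ is a weak solution to \eqref{eq:P} in each of the following cases:
\begin{enumerate}
\item $\rho\in L^1(\Omega)$ and $\psi\in L^1(\del\Omega)$;
\item more generally, at least one of $\mu^+$, $\mu^-$ vanishes on all $\Haus^{m-1}$-null sets;
\item $m=2$;
\item $u$ has no light segments in $\overline\Omega$.
\end{enumerate}
\end{introthm}

It follows from the exact Euler--Lagrange equation for arbitrary measures, which shows that the obstruction of \cite{BIMM} is the only one.

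\begin{introthm}\label{thm:B}
Let $\Omega,\rho,\psi$ be as in Theorem \ref{thm:A}. A function $u\in\mathscr A(\Omega)$ minimises $I_\mu$ if and only if $w\in L^1(\Omega)$ and there is a finite measure $\pi\geq0$ on $\Gamma_u$ such that
\begin{equation}\label{eq:EL}
\int_\Omega wDu\cdot D\eta\,dx+\int_{\Gamma_u}\big(\eta(x)-\eta(y)\big)\,d\pi(x,y)=\int_{\overline\Omega}\eta\,d\mu\qquad\text{for every }\eta\in\lip(\overline\Omega).
\end{equation}
In this case:
\begin{enumerate}
\item $\pi$ can be chosen so that its marginals satisfy $\pi_1\leq\mu^+$ and $\pi_2\leq\mu^-$;
\item $\Haus^{m-1}(S_u)=0$;
\item the datum $\nu\doteq\mu-\pi_1+\pi_2$, for which $u$ is a weak solution, equals $\mu$ outside $S_u$, is nonnegative on $S_u^+$ and is nonpositive on $S_u^-$.
\end{enumerate}
\end{introthm}

In particular, \eqref{eq:weak} always holds for test functions vanishing on $S_u$. This extends the solvability part of \cite[Theorem 3]{Man26b} to all convex domains and all finite measures.

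The method is local. Let $U\subseteq\R^m$ be open and let $\rho$ be a signed Radon measure on $U$. A weakly space-like $u$ is a \emph{local minimiser} if no weakly space-like perturbation, compactly supported in a ball $B\Subset U$, lowers the action on $B$. We define $S_u^\pm$ and $S_u$ using segments contained in $U$.

\begin{introthm}\label{thm:C}
Let $u$ be a local minimiser in $U$ with $w\in L^1_\loc(U)$. Then $\Haus^{m-1}(S_u)=0$ and, in the sense of distributions,
\[
-\div(wDu)=\rho-\lambda,\qquad\text{where $\lambda$ is a measure with}\quad-\rho^-\res S_u^-\leq\lambda\leq\rho^+\res S_u^+ .
\]
\end{introthm}

\begin{cor*}
Let $\rho$ be a finite measure vanishing on $\Haus^{m-1}$-null sets, for instance $\rho\in L^1$. The minimiser of the action solves $-\div(wDu)=\rho$ in distributions in both of the following settings:
\begin{enumerate}
\item the Dirichlet problem on any bounded domain, with a continuous boundary datum that has a weakly space-like extension without light segments;
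\item the entire problem in $\mathscr X\doteq\{v\in D^{1,2}(\R^m):|Dv|\leq1\}$, $m\geq3$.
\end{enumerate}
If $m=2$, then \emph{(i)} holds for every finite measure.
\end{cor*}

The remaining results show that the hypotheses cannot be removed. For $m\geq3$, the simplest measure excluded by Theorem \ref{thm:A} is already a counterexample.

\begin{introthm}\label{thm:D}
Let $m\geq3$, $a,\ell>0$, $p=\ell e_m$ and $\rho=a(\delta_p-\delta_{-p})$, and let $3\ell<R\leq\infty$. Consider in $B_R$ either the capillary problem with $\psi=0$ (if $R<\infty$), or the Dirichlet problem with $u=0$ on $\del B_R$ (at infinity if $R=\infty$). There is a threshold $0<a_*\leq C_m\ell^{m-1}$ such that a weak solution exists if and only if $a\leq a_*$. For $a\geq a_*$ the minimiser does not depend on $a$ and has a light segment joining $-p$ to $p$.
\end{introthm}

This settles the case $m=3$ listed as open in the introduction of \cite{Man26b}. For $m=3$ and $R=\infty$ it contradicts the existence statement for arbitrary point charges in \cite{Kie12}. That statement had been questioned in \cite[Section 4]{BDP16}, and sufficient conditions on the charges and their distances were given in \cite{BCF19}.

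\begin{introthm}\label{thm:E}
\leavevmode
\begin{enumerate}
\item On every bounded convex domain of $\R^m$, $m\geq3$, there are compatible data for which \eqref{eq:P} has no weak solution, although $|\mu|$ vanishes on all sets of Hausdorff dimension less than $m-1$.
\item On every bounded non-convex $C^2$ domain of $\R^m$, $m\geq2$, there is $\rho\in C_c^\infty(\Omega)$ with zero mean for which \eqref{eq:P} with $\psi=0$ has no weak solution.
\end{enumerate}
\end{introthm}

Thus a bounded $C^2$ domain is convex if and only if \eqref{eq:P} is solvable for all compatible $L^1$ data. Part (ii) is a Lorentzian relative of Finn's non-existence theorem for minimal graphs \cite{Fin65}. We deal with solvability only: we do not extend the gradient and $W^{2,2}$ estimates of \cite{Man26b} to general convex domains.

\subsection*{Strategy}

We do not approximate the data. The variation $u+t\eta$ is in general not admissible, so we replace it by its lower $1$-Lipschitz envelope. Perturbing a potential and then restoring the constraint is a classical device in optimal transport \cite{Gan94}. Here the difficulty is to show that the correction costs only $o(t)$ in the singular functional $J$.

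If $|D\eta|\leq1$, the correction takes place in the set $A_t$ of upper endpoints of chords of slope greater than $1-t$. The key estimate, a multidimensional form of Riesz's rising sun lemma, is
\[
\int_{A_t}(1-|Du|)\,dx\leq mt\,|A_t| .
\]
So $w\gtrsim t^{-1/2}$ on half of $A_t$, and $w\in L^1$ forces $|A_t|=o(\sqrt t)$. The area of the graph over $A_t$ is then $o(t)$, as required. The same bound on $|A_t|$ controls the size of $S_u$.

\section{Preliminaries on the variational problem}

We set $w=+\infty$ and $w^{-1}=0$ where $|Du|=1$. Note that $w=w|Du|^2+w^{-1}$. On a convex domain, the weakly space-like functions are the $1$-Lipschitz functions on $\overline\Omega$. For compatible data $I_\mu$ is invariant under adding constants, so competitors need not have zero mean. For $|p|<1$ and $|q|\leq1$,
\begin{equation}\label{eq:dom}
|\mathscr L(q)-\mathscr L(p)|\leq\frac{\big||q|^2-|p|^2\big|}{\sqrt{1-|p|^2}}\leq\frac{2|q-p|}{\sqrt{1-|p|^2}} .
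\end{equation}

The next lemma is standard, see \cite{BDP16,BIMM}. Besides the capillary problem, it applies to the Dirichlet problem with zero boundary values and to the entire problem, with $\mu=\rho$ and compactly supported $\eta$.

\begin{lem}\label{lem:basic}
Let $u$ be the minimiser.
\begin{enumerate}
\item We have $\int w|Du|^2\,dx\leq\int u\,d\mu$. In particular, $w$ is integrable on bounded sets.
\item If $u+\eta$ is weakly space-like, then $\int wDu\cdot D\eta\,dx\geq\int\eta\,d\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
Minimality gives $J(u)-J((1-t)u)\leq t\int u\,d\mu$. The quotient $t^{-1}(\mathscr L(Du)-\mathscr L((1-t)Du))$ is nonnegative and tends to $w|Du|^2$, so (i) follows from Fatou's lemma. For (ii), compare $u$ with $u+t\eta$, $0<t<1$, and use \eqref{eq:dom} and dominated convergence.
\end{proof}

\section{Almost light-like chords}

In this section and the next, $\Omega$ is a bounded convex domain and $u$ is any $1$-Lipschitz function on $\overline\Omega$. No minimality is assumed. For $0<\eps<1$ consider the open set
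\[
A_\eps\doteq\big\{x\in\Omega\ :\ u(x)-u(y)>(1-\eps)|x-y|\ \text{ for some }y\in\overline\Omega\big\},
\]
which shrinks as $\eps$ decreases.

\subsection{A rising sun lemma}

\begin{lem}\label{lem:sun}
For every $0<\eps<1$,
\begin{equation}\label{eq:sun}
\int_{A_\eps}(1-|Du|)\,dx\leq m\eps|A_\eps|,
\end{equation}
and
\begin{equation}\label{eq:weaktype}
|A_\eps|\leq2\,\big|\{w\geq(4m\eps)^{-1/2}\}\big| .
\end{equation}
If moreover $w\in L^1(\Omega)$, then as $\eps\to0$
\begin{equation}\label{eq:small}
|A_\eps|=o(\sqrt\eps),\qquad\int_{A_\eps}w^{-1}\,dx=o(\eps).
\end{equation}
\end{lem}

\begin{proof}
\textit{Step 1. Star-shaped cells.} Let $\{y_j\}$ be a dense sequence of distinct points of $\Omega$, and set
\[
b_j(x)\doteq u(y_j)+(1-\eps)|x-y_j|,\qquad A^k\doteq\Big\{x\in\Omega:u(x)>\min_{j\leq k}b_j(x)\Big\}.
\]
The sets $A^k$ increase to $A_\eps$, so it suffices to prove \eqref{eq:sun} with $A^k$ in place of $A_\eps$. Fix $k$. The cells
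\[
V_j\doteq\{x\in\Omega:b_j(x)\leq b_i(x)\text{ for all }i\leq k\},\qquad j\leq k,
\]
cover $\Omega$. They overlap in null sets, because for $i\neq j$ the gradient of $b_i-b_j$ does not vanish off the line through $y_i$ and $y_j$. Each nonempty $V_j$ is star-shaped about $y_j$. Indeed, let $x\in V_j$ and let $z$ lie between $y_j$ and $x$. Then $z\in\Omega$ by convexity, and
\[
b_j(z)=b_j(x)-(1-\eps)|x-z|\leq b_i(x)-(1-\eps)|x-z|\leq b_i(z).
\]

\textit{Step 2. Integration along rays.} Use polar coordinates $(r,\omega)$ centred at $y_j$, and let $R=R(\omega)$ be the length of the ray of $V_j$ in direction $\omega$. The function $f\doteq(u-b_j)_+$ satisfies $0\leq f\leq\eps r$, as $u$ is $1$-Lipschitz. Therefore
\[
\int_0^R\del_rf\;r^{m-1}dr=f(R)R^{m-1}-(m-1)\int_0^Rf\,r^{m-2}dr\geq-(m-1)\eps\int_0^R\mathbf 1_{\{f>0\}}\,r^{m-1}dr .
\]
On the other hand, $\del_rf\leq(|Du|-1+\eps)\mathbf 1_{\{f>0\}}$ a.e., and $V_j\cap\{f>0\}=V_j\cap A^k$. Integrating in $\omega$ we get
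\[
\int_{V_j\cap A^k}(1-|Du|)\,dx\leq m\eps\,|V_j\cap A^k| .
\]
Summing over $j$ and letting $k\to\infty$ proves \eqref{eq:sun}.

\textit{Step 3. Conclusion.} Since $w^{-2}\leq2(1-|Du|)$, we have $\int_{A_\eps}w^{-2}\,dx\leq2m\eps|A_\eps|$. By Chebyshev's inequality, $w^{-2}\leq4m\eps$ on at least half of $A_\eps$, which gives \eqref{eq:weaktype}. If $w\in L^1$, then $|\{w\geq s\}|=o(1/s)$ as $s\to\infty$, so $|A_\eps|=o(\sqrt\eps)$. Finally, the Cauchy--Schwarz inequality yields $\int_{A_\eps}w^{-1}\,dx\leq\sqrt{2m\eps}\,|A_\eps|=o(\eps)$.
\end{proof}

\subsection{The size of the set of light segments}

Under the assumption $w\in L^q$, it is shown in \cite[Theorem 1.11]{DM26} that $\Haus^{m-q/2}(S_u)=0$, and that $S_u$ is empty if $q\geq m-1$. Lemma \ref{lem:sun} lowers the dimension to $m-q$, up to the boundary.

\begin{prop}\label{prop:size}
If $w\in L^q(\Omega)$ for some $1\leq q\leq m-1$, then $\Haus^{m-q}(S_u)=0$.
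\end{prop}

\begin{proof}
For $\delta>0$ let $M_\delta$ be the compact set of midpoints of light segments of length $2\delta$. Thus $z\in M_\delta$ if there is a unit vector $e$ with $z\pm\delta e\in\overline\Omega$ and $u(z\pm\delta e)=u(z)\pm\delta$. We use twice the inequality
\begin{equation}\label{eq:par}
|\alpha+\beta|+|\alpha-\beta|\leq2\sqrt{|\alpha|^2+|\beta|^2},\qquad\alpha,\beta\in\R^m.
\end{equation}

\textit{Step 1. Covering the midpoints.} Let $z\in M_\delta$ and $x\in\Omega$, with $|x-z|<r<\delta/2$, and put $y=z-\delta e$. By \eqref{eq:par} and $|x-y|\geq\delta/2$,
\[
u(x)-u(y)\geq2\delta-|x-z-\delta e|>|x-y|-\frac{r^2}\delta\geq\Big(1-\frac{2r^2}{\delta^2}\Big)|x-y| .
\]
Hence $\Omega\cap B_r(z)\subseteq A_{2r^2/\delta^2}$. Take a maximal $2r$-separated subset of $M_\delta$, with $N(r)$ points. The balls of radius $r$ about these points are disjoint, and by convexity each meets $\Omega$ in volume at least $cr^m$. By \eqref{eq:weaktype},
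\[
N(r)\,r^m\leq C\,\big|\{w\geq\delta/(r\sqrt{8m})\}\big|=o(r^q)\qquad\text{as }r\to0.
\]
The balls of radius $2r$ about the same points cover $M_\delta$. Thus $\Haus^{m-q}(M_\delta)=0$.

\textit{Step 2. Endpoints.} As for transport rays (cf.\ \cite{CFM02}), the direction $e$ is a Lipschitz function of $z$. Let $z,z'\in M_\delta$ have directions $e,e'$, and put $h=z-z'$. Then
\begin{align*}
4\delta&=\big[u(z+\delta e)-u(z'-\delta e')\big]+\big[u(z'+\delta e')-u(z-\delta e)\big]\\
&\leq|\delta(e+e')+h|+|\delta(e+e')-h|\leq2\sqrt{\delta^2(4-|e-e'|^2)+|h|^2},
\end{align*}
that is, $\delta|e-e'|\leq|z-z'|$. So the maps $z\mapsto z\pm\delta e(z)$ are well defined and Lipschitz on $M_\delta$, and their images are $\Haus^{m-q}$-null. The set $S_u^\pm$ is the union of these images over $\delta=1,\frac12,\frac13,\dots$
\end{proof}

\section{The first variation}

For $\eta\in\lip(\overline\Omega)$ and $x\in\overline\Omega$, let $\eta_*(x)$ be the least value of $\eta$ on the set consisting of $x$ and the light segments descending from it:
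\[
\eta_*(x)\doteq\min\{\eta(y)\ :\ y\in\overline\Omega,\ u(x)-u(y)=|x-y|\}.
\]
Clearly $\min\eta\leq\eta_*\leq\eta$, and $\eta_*=\eta$ outside $S_u^+$.

\begin{prop}\label{prop:var}
Assume $w\in L^1(\Omega)$ and let $\eta$ be $1$-Lipschitz. For $0<t<1$ define
\[
u_t(x)\doteq\min_{y\in\overline\Omega}\big\{u(y)+t\eta(y)+|x-y|\big\}.
\]
Then:
\begin{enumerate}
\item $u_t$ is $1$-Lipschitz and $u+t\min\eta\leq u_t\leq u+t\eta$;
\item $(u_t-u)/t\to\eta_*$ at every point of $\overline\Omega$ as $t\to0$;
\item $\displaystyle\limsup_{t\to0}\frac{J(u_t)-J(u)}t\leq\int_\Omega wDu\cdot D\eta\,dx$.
\end{enumerate}
\end{prop}

\begin{proof}
A minimum of $1$-Lipschitz functions is $1$-Lipschitz. Fix $x$ and put $g(y)\doteq u(y)-u(x)+|x-y|\geq0$, so that
\[
\frac{u_t(x)-u(x)}t=\min_{y\in\overline\Omega}\Big\{\eta(y)+\frac{g(y)}t\Big\}.
\]
This quantity lies between $\min\eta$ and $\eta_*(x)$, which proves (i). If the minimum is attained at $y_t$, then $g(y_t)\leq t\operatorname{osc}\eta$, so every limit point of $y_t$ is a zero of $g$. Hence $\liminf_{t\to0}\eta(y_t)\geq\eta_*(x)$, and (ii) follows.

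If $x\in\Omega$ and $u_t(x)<u(x)+t\eta(x)$, there is $y$ with
\[
u(x)-u(y)>|x-y|+t(\eta(y)-\eta(x))\geq(1-t)|x-y|,
\]
so $x\in A_t$. Therefore $u_t=u+t\eta$ on $\Omega\setminus A_t$. Almost everywhere on this set we have $Du_t=Du+tD\eta$, and in particular $|Du+tD\eta|\leq1$. On $A_t$ we simply use $\mathscr L(Du_t)-\mathscr L(Du)\leq1-\mathscr L(Du)=w^{-1}$. Thus
\[
\frac{J(u_t)-J(u)}t\leq\frac1t\int_{A_t}w^{-1}\,dx+\int_{\Omega\setminus A_t}\frac{\mathscr L(Du+tD\eta)-\mathscr L(Du)}t\,dx .
\]
The first term tends to zero by \eqref{eq:small}. By \eqref{eq:dom}, the second integrand is bounded in absolute value by $2w$. Moreover $|Du|<1$ a.e., and the sets $A_t$ decrease to a null set. Dominated convergence gives (iii).
\end{proof}

Suppose now that $\mu$ is a finite measure on $\overline\Omega$ and that $I_\mu(u)\leq I_\mu(u_t)$ for small $t$. Dividing by $t$ and using Proposition \ref{prop:var} and dominated convergence, we obtain
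\begin{equation}\label{eq:main}
\int_{\overline\Omega}\eta_*\,d\mu\leq\int_\Omega wDu\cdot D\eta\,dx .
\end{equation}
Both sides are positively homogeneous in $\eta$, so the normalisation of the Lipschitz constant is irrelevant. Consider the defect
\[
\lambda(\eta)\doteq\int_{\overline\Omega}\eta\,d\mu-\int_\Omega wDu\cdot D\eta\,dx .
\]
If $\eta\geq0$, then $0\leq\eta-\eta_*\leq\eta\,\mathbf 1_{S_u^+}$, and \eqref{eq:main} gives
\begin{equation}\label{eq:defect}
\lambda(\eta)\leq\int_{\overline\Omega}(\eta-\eta_*)\,d\mu\leq\int_{S_u^+}\eta\,d\mu^+ .
\end{equation}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{thm:B}}

Assume \eqref{eq:EL} and let $v\in\mathscr A(\Omega)$. By the convexity of $\mathscr L$ and \eqref{eq:EL} with $\eta=v-u$,
\[
I_\mu(v)-I_\mu(u)\geq\int_\Omega wDu\cdot D(v-u)\,dx-\int_{\overline\Omega}(v-u)\,d\mu=\int_{\Gamma_u}\big(|x-y|-v(x)+v(y)\big)\,d\pi\geq0 .
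\]

Conversely, let $u$ be the minimiser. By Lemma \ref{lem:basic}, $w\in L^1(\Omega)$, so (ii) follows from Proposition \ref{prop:size}.

\textit{Step 1. The defect is a measure.} Apply \eqref{eq:defect} to $(u,\mu)$ and to $(-u,-\mu)$. For every Lipschitz $\eta\geq0$ we find
\[
-\int_{S_u^-}\eta\,d\mu^-\leq\lambda(\eta)\leq\int_{S_u^+}\eta\,d\mu^+ .
\]
Hence $|\lambda(\eta)|\leq\int|\eta|\,d|\mu|$ for all Lipschitz $\eta$. So $\lambda$ is a finite measure on $\overline\Omega$, and
\begin{equation}\label{eq:lambda}
\lambda^+\leq\mu^+\res S_u^+,\qquad\lambda^-\leq\mu^-\res S_u^-,\qquad\lambda(\overline\Omega)=0 .
\end{equation}

\textit{Step 2. The defect travels along light segments.} By Lemma \ref{lem:basic}(ii), $\int v\,d\lambda\leq\int u\,d\lambda$ for every $1$-Lipschitz $v$. The Kantorovich--Rubinstein theorem \cite[Theorem 1.14]{Vil03} provides a measure $\pi\geq0$ on $\overline\Omega\times\overline\Omega$, with marginals $\lambda^+$ and $\lambda^-$, such that
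\[
\int|x-y|\,d\pi=\sup_{\lip(v)\leq1}\int v\,d\lambda=\int u\,d\lambda=\int\big(u(x)-u(y)\big)\,d\pi .
\]
Thus $u(x)-u(y)=|x-y|$ for $\pi$-a.e.\ $(x,y)$. The diagonal is $\pi$-null because $\lambda^+\perp\lambda^-$. So $\pi$ is concentrated on $\Gamma_u$, which proves \eqref{eq:EL} and (i).

\textit{Step 3. The sign of $\nu$.} The measure $\nu=\mu-\lambda$ agrees with $\mu$ outside $S_u$ by \eqref{eq:lambda}. Since $u$ is a weak solution with datum $\nu$, it minimises $I_\nu$, and \eqref{eq:main} gives $\int(\eta-\eta_*)\,d\nu\geq0$ for every Lipschitz $\eta$.

The set $S_u^+$ is the union of the compact sets $T_k$ of upper endpoints of light segments of length at least $1/k$. Let $K\subseteq T_k$ be compact with diameter less than $1/k$, and let $\eta_j\doteq(1-j\dist(\cdot,K))_+$. Then $\eta_j\to\mathbf 1_K$. Also $(\eta_j)_*\to0$ everywhere, because from each point of $K$ a light segment descends to a point outside $K$. Hence $\nu(K)\geq0$. By inner regularity, $\nu$ is nonnegative on $S_u^+$. The claim on $S_u^-$ follows by symmetry.\qed

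\subsection{Proof of Theorem \ref{thm:A}}

By \eqref{eq:lambda}, $\lambda=0$ as soon as $\mu^+(S_u^+)=0$ or $\mu^-(S_u^-)=0$. This is obvious in case (iv). In cases (i) and (ii) it follows from $\Haus^{m-1}(S_u)=0$. If $m=2$, then $\Haus^1(S_u)=0$, so $S_u$ is empty.\qed

\subsection{Proof of Theorem \ref{thm:C} and of its corollary}

Proposition \ref{prop:size}, applied on countably many balls, gives $\Haus^{m-1}(S_u)=0$. Let $B\Subset U$ be a ball and let $0\leq\eta\in\lip_c(B)$. Construct $u_t$ on $\overline B$ as in Proposition \ref{prop:var}. Since $u\leq u_t\leq u+t\eta$, the difference $u_t-u$ is compactly supported in $B$, so $u_t$ is a competitor. Hence \eqref{eq:defect} holds with $\mu=\rho\res B$. The same applies to $(-u,-\rho)$. By a partition of unity, the distribution $\lambda\doteq\rho+\div(wDu)$ satisfies
\[
-\int_{S_u^-}\eta\,d\rho^-\leq\lambda(\eta)\leq\int_{S_u^+}\eta\,d\rho^+\qquad\text{for all }0\leq\eta\in\lip_c(U),
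\]
which proves the theorem.

In both settings of the corollary the minimiser is a local minimiser, so it only remains to check that $w\in L^1_\loc$. For the Dirichlet problem, with $\rho$ a finite measure and a boundary datum as stated, this is proved in \cite{BIMM} (see Section 1.2 there). For the entire problem it is Lemma \ref{lem:basic}(i).\qed

\subsection{Proof of Theorem \ref{thm:D}}

In the Dirichlet case, a weak solution is a weakly space-like function that vanishes on the boundary (or at infinity), has $w\in L^1_\loc$, and satisfies the equation against $\lip_c(B_R)$. For $R=\infty$ the minimiser is taken in $\mathscr X$, whose elements vanish at infinity \cite{BDP16}.

Here too a weak solution is the minimiser. Indeed, let $T_\eps(s)\doteq\operatorname{sign}(s)(|s|-\eps)_+$. Testing with $T_\eps(u)$ gives $\int w|Du|^2\,dx=\int u\,d\rho<\infty$. For any competitor $\phi$ we have $w|Du||D\phi|\leq2w|Du|^2+2|Du||D\phi|\in L^1$. So testing with $T_\eps(\phi)$ and letting $\eps\to0$ gives the equation against $\phi$, and convexity gives minimality.

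Write $x=(y,x_m)$ and let $u=u_a$ be the minimiser. By uniqueness, $u$ is odd in $x_m$, and therefore $u(p)\leq\ell$. By Theorem \ref{thm:B} or \ref{thm:C} and oddness, $u_a$ is a weak solution for the charge $b(a)(\delta_p-\delta_{-p})$, for some $0\leq b(a)\leq a$.

\medskip
\textit{Step 1. If $u_a(p)<\ell$, then $b(a)=a$.} The function
\[
\tilde u\doteq\min\big\{\max\{u,\ \ell-|x-p|\},\ |x+p|-\ell\big\}
\]
is weakly space-like, and $\tilde u(\pm p)=\pm\ell$. In the Dirichlet case $\tilde u-u$ has compact support. Lemma \ref{lem:basic}(ii) with $\eta=\tilde u-u$ gives $2b(a)(\ell-u(p))\geq2a(\ell-u(p))$, and the claim follows.

\medskip
\textit{Step 2. A barrier with finite flux.} We use spheroidal coordinates. Let
\[
r_\pm\doteq|x\pm p|,\qquad s\doteq\tfrac12(r_++r_-),\qquad v\doteq\tfrac12(r_+-r_-).
\]
Then $|x|\leq s$, $|v|\leq\ell\leq s$, $v(p)=\ell$, and $v$ has the sign of $x_m$. Off the segment $\{s=\ell\}$,
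\[
Ds\cdot Dv=0,\qquad 1-|Dv|^2=|Ds|^2=\frac{s^2-\ell^2}{s^2-v^2},\qquad \ell^2|y|^2=(s^2-\ell^2)(\ell^2-v^2).
\]
Hence $w_v\leq s/|y|$, which is locally integrable because $m\geq3$. In $H\doteq\{x_m>0\}$ we have $\Delta v=\frac{m-1}2(r_+^{-1}-r_-^{-1})\leq0$. Also $Dw_v\cdot Dv\leq0$ in $H$, since for fixed $s$ the function $w_v$ decreases in $v\geq0$. Thus the field $\sigma_v\doteq w_vDv$ satisfies
\[
\div\sigma_v\leq0\quad\text{in }H\cap\{s>\ell\},\qquad\sigma_v=\frac\ell{|y|}\,e_m\quad\text{on }\del H\setminus\{0\}.
\]
Let $\zeta\doteq\big(1-\frac{s-\ell}{2\ell}\big)_+$. Then $0\leq\zeta\leq1$, $\zeta(p)=1$, $|D\zeta|\leq\frac1{2\ell}$, and $\zeta$ is supported in $\overline{B_{3\ell}}$. We claim that, for every Lipschitz function $0\leq f\leq1$,
\begin{equation}\label{eq:flux}
-\int_H\zeta\,\sigma_v\cdot Df\,dx\leq\int_{\{|y|<3\ell\}}\frac\ell{|y|}\,dy=c_m\ell^{m-1}.
\end{equation}
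To see this, take nonnegative Lipschitz functions $\chi_j(s)$ that vanish near $s=\ell$ and increase to $\zeta$ on $\{s>\ell\}$. Since $Ds\cdot\sigma_v=0$, we have $\div(\chi_j\sigma_v)\leq0$ in $H$. The divergence theorem gives \eqref{eq:flux} with $\chi_j$ in place of $\zeta$, and we let $j\to\infty$.

\medskip
\textit{Step 3. If $u_a(p)<\ell$, then $a\leq C_m\ell^{m-1}$.} Put $\sigma\doteq wDu$ and
\[
\theta\doteq\min\Big\{1,\frac{(v-u)_+}{\ell-u(p)}\Big\}.
\]
Then $\theta(p)=1$ and $\theta=0$ on $\{x_m=0\}$. By Step 1, testing with $\zeta\theta\mathbf 1_H$ gives
\[
a=\int_H\zeta\,\sigma\cdot D\theta\,dx+\int_H\theta\,\sigma\cdot D\zeta\,dx .
\]
The monotonicity of $D\mathscr L$ implies $\sigma\cdot D\theta\leq\sigma_v\cdot D\theta$ a.e. So the first integral is at most $c_m\ell^{m-1}$, by \eqref{eq:flux} with $f=1-\theta$. By Lemma \ref{lem:basic}(i) and symmetry, $\int_{H\cap B_R}w|Du|^2\,dx\leq a\ell$. Since $|\sigma|\leq w|Du|^2+1$, the second integral is at most $(a\ell+|B_{3\ell}|)/(2\ell)$. Hence
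\[
a\leq2c_m\ell^{m-1}+|B_{3\ell}|/\ell=C_m\ell^{m-1}.
\]

\textit{Step 4. Conclusion.} Every competitor $\phi$ satisfies $\phi(p)-\phi(-p)\leq2\ell$. Consequently, if $u_a(p)=\ell$, then $u_{a'}=u_a$ for all $a'\geq a$.

Fix $a_1>C_m\ell^{m-1}$. By Step 3, $u^*\doteq u_{a_1}$ satisfies $u^*(p)=\ell$. Set $a_*\doteq b(a_1)$. Then $u^*$ is a weak solution, hence the minimiser, for $a=a_*$. In particular $a_*>0$, since $u^*$ is not constant. For $a>a_*$ the minimiser is still $u^*$, which does not solve the equation with charge $a$. So there is no weak solution.

Finally let $a<a_*$. If $u_a(p)=\ell$, then $u_a=u^*$ and $a_*=b(a)\leq a$, a contradiction. Hence $u_a(p)<\ell$. By Step 1, $u_a$ is a weak solution, and by Step 3, $a\leq C_m\ell^{m-1}$. The last bound also gives $a_*\leq C_m\ell^{m-1}$.\qed

\subsection{Proof of Theorem \ref{thm:E}(i)}

We adapt to a Cantor set the ansatz that produces a light segment in \cite{BIMM}. Assume $0\in\Omega$, and write $x=(y,x_m)$.

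\medskip
\textit{Step 1. The Cantor set.} Let $\ell_k\doteq4^{-k}(k+1)^{-2}$, so that $\frac1{16}\leq\ell_{k+1}/\ell_k\leq\frac14$. Let $E_0\subset\R^2$ be the four-corner Cantor set whose $k$-th generation consists of $4^k$ squares of side $\ell_k$. Then
\[
\int_{\{\dist(\cdot,E_0)<1\}}\frac{dy}{\dist(y,E_0)}\leq\sum_{k\geq0}\frac{9\cdot4^k\ell_k^2}{\ell_{k+1}}\leq144\sum_{k\geq0}\frac1{(k+1)^2}<\infty .
\]
Consider the probability measure that gives mass $4^{-k}$ to each square of generation $k$. A disc of radius $r\in[\ell_{k+1},\ell_k)$ meets boundedly many of these squares, so its mass is at most $C4^{-k}\leq Cr\log^2(2/r)$.

Let $E\doteq\tau(E_0\times[0,1]^{m-3})\subset\R^{m-1}$, with $\tau>0$ so small that $E\times[-\tau,\tau]\subset\Omega$. Then $1/\dist(\cdot,E)\in L^1_\loc(\R^{m-1})$. Moreover, $E$ carries a probability measure $\vartheta$ that gives mass at most $Cr^{m-2}\log^2(2/r)$ to balls of radius $r<1$.

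\medskip
\textit{Step 2. A weak solution with $L^1$ data.} Let $d$ be a regularised distance from $E$ \cite[Chapter VI, Theorem 2]{Ste70}. It is comparable to $\dist(\cdot,E)$ and smooth off $E$, with $|Dd|\leq C$ and $|D^2d|\leq C/d$. Set
\[
h\doteq1-\kappa d^2,\qquad u(y,x_m)\doteq x_mh(y).
\]
For small $\kappa>0$, on $\overline\Omega\setminus(E\times\R)$ we have
\[
w^{-2}=1-h^2-x_m^2|Dh|^2=\kappa d^2\big(2-\kappa d^2-4\kappa x_m^2|Dd|^2\big)\in[\kappa d^2,2\kappa d^2].
\]
Since $|Dh|\leq Cd$ and $|D^2h|\leq C$, it follows that $w+|\del_mw|\leq C/d$ and $|D_yw|\leq C/d^2$. So the field $\sigma\doteq wDu=(wx_mDh,\,wh)$ has bounded horizontal part, and $|\sigma|+|\div\sigma|\leq C/d$ off $E\times\R$.

Define $\rho_0\doteq-\div\sigma$ and $\psi_0\doteq-\sigma\cdot n$ off $E\times\R$, and set both to zero on it. Then $\rho_0\in L^1(\Omega)$. Also $|\psi_0|\leq C+C|n_m|/d$, which is integrable on $\del\Omega$, as one sees by projecting the upper and lower parts of $\del\Omega$ onto $\R^{m-1}$.

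Now integrate $\sigma$ by parts against $\eta\,\chi(d/r)$, where $\chi$ is smooth, $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Only the horizontal part of $\sigma$ meets the gradient of the cut-off. The corresponding term is at most $C\int_{\Omega\cap\{d<2r\}}d^{-1}dx$, which tends to zero as $r\to0$. Hence $u$ is a weak solution with the compatible data $(\rho_0,\psi_0)$.

\medskip
\textit{Step 3. Conclusion.} For $y\in E$ and $0<t<\tau$, the pair $((y,t),(y,-t))$ belongs to $\Gamma_u$. Let $\pi$ be the image of $\vartheta\otimes dt$ under this parametrisation, and take the data $\rho\doteq\rho_0\,dx+\pi_1-\pi_2$ and $\psi\doteq\psi_0$. By Theorem \ref{thm:B}, $u$ is the minimiser up to a constant. It is not a weak solution, since $\pi_1\neq\pi_2$, and so there is none.

Finally, $\pi_1+\pi_2$ gives mass at most $Cr^{m-1}\log^2(2/r)$ to balls of radius $r<1$. It therefore vanishes on all sets of dimension less than $m-1$, and so does $|\mu|$.\qed

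\subsection{Proof of Theorem \ref{thm:E}(ii)}

Let $d_\Omega$ be the intrinsic distance of $\Omega$. If it agreed with the Euclidean one, then $\overline\Omega$, and hence $\Omega$, would be convex. So, after a translation, $0\in\Omega$ and $d_\Omega(0,z)>|z|$ for some $z\in\Omega$.

\medskip
\textit{Step 1. A necessary condition.} We show that, if $u$ is a weak solution with $\rho\in C_c^\infty(\Omega)$ and $\psi=0$, then
\begin{equation}\label{eq:nec}
\int_\Omega w\,dx\leq\int_\Omega|x|\,|\rho|\,dx+C,
\end{equation}
where $C$ depends only on $\Omega$.

Extend $u$ to a neighbourhood of $\overline\Omega$ by composing it with the nearest point projection onto $\overline\Omega$. As $\del\Omega$ is $C^2$, the extension is Lipschitz and $|Du|\leq1+C\dist(\cdot,\Omega)$ a.e. For small $t>0$ let
\[
\eta_t(x)\doteq u((1-t)x),\qquad G_t\doteq\{x\in\Omega:(1-t)x\in\Omega\}.
\]
Both $\Omega\setminus G_t$ and $\Omega\setminus(1-t)G_t$ lie within distance $Ct$ of $\del\Omega$, so they have volume at most $Ct$. By the Cauchy--Schwarz inequality, $wDu\cdot q\leq w-\sqrt{1-|q|^2}$ whenever $|q|\leq1$. Hence, almost everywhere,
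\[
wDu\cdot D\eta_t\leq
\begin{cases}
(1-t)\big[w(x)-w^{-1}((1-t)x)\big]&\text{in }G_t,\\
(1-t)w+Ctw&\text{in }\Omega\setminus G_t .
\end{cases}
\]
Test the equation with $\eta_t$, change variables, and use $(1-t)^{1-m}\geq1$ and $w^{-1}\leq1$. This gives
\[
\int_\Omega\eta_t\rho\,dx\leq(1-t)\int_\Omega w\,dx-\int_\Omega w^{-1}dx+Ct+Ct\int_{\Omega\setminus G_t}w\,dx .
\]
Testing with $u$ gives $\int_\Omega u\rho\,dx=\int_\Omega(w-w^{-1})\,dx$. Moreover $|u-\eta_t|\leq t|x|$ on the support of $\rho$ for small $t$. Subtracting, dividing by $t$ and letting $t\to0$ proves \eqref{eq:nec}, because $w\in L^1(\Omega)$.

\medskip
\textit{Step 2. Conclusion.} Choose $r>0$ with $4r<d_\Omega(0,z)-|z|$ and $B_r(0),B_r(z)\Subset\Omega$. Let $f_0$ and $f_z$ be smooth probability densities supported in these two balls, and let $\rho\doteq a(f_z-f_0)$ with $a>0$. If a weak solution exists, we test with the weakly space-like function $d_\Omega(0,\cdot)$ and use \eqref{eq:nec} to obtain
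\[
a\big(d_\Omega(0,z)-2r\big)\leq\int_\Omega w\,dx\leq a\big(|z|+2r\big)+C .
\]
This is false for large $a$.\qed

\end{document}
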